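# Norm compression for two-row block matrices, additivity for qubit channels, and the Pythagorean theorem for every partition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Audenaert's conjectured Schatten norm compression inequality for $2\times N$ block matrices for all $p\ge2$. We deduce that every quantum channel with a qubit output has multiplicative maximal output norms and additive Holevo information. We also deduce that the entanglement cost of every state on $\mathbb C^2\otimes\mathbb C^n$ equals its entanglement of formation. Finally, we prove the Bourin–Lee Pythagorean identity for every partition of a matrix into blocks.

## 1. Results

All spaces are finite dimensional, and $\|X\|_p=(\operatorname{Tr}|X|^p)^{1/p}$. Complex powers, logarithms and arguments are principal.

Bourin and Lee [4] proved that a matrix $T$ partitioned into row or column compatible blocks $T_k$ satisfies $|T|^2=\sum_k U_k|T_k|^2U_k^*$ for some isometries $U_k$. This implies the Bhatia–Kittaneh inequality $\|T\|_p^2\le\sum_k\|T_k\|_p^2$ for $p\ge2$ [3].

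For a grid partition, that inequality bounds $\|T\|_p$ by the $2$-norm of the matrix of block norms. Audenaert [1] conjectured that, for two block rows, the $2$-norm can be replaced by the $p$-norm. We prove this.

**Theorem 1.** *For $2\le p\le\infty$ and blocks of any compatible sizes,*
$$
\left\|\begin{pmatrix}A_1&\cdots&A_N\\ B_1&\cdots&B_N\end{pmatrix}\right\|_p\le
\left\|\begin{pmatrix}\|A_1\|_p&\cdots&\|A_N\|_p\\ \|B_1\|_p&\cdots&\|B_N\|_p\end{pmatrix}\right\|_p .
$$

Nonnegative scalar blocks give equality, so the bound is optimal for every choice of block norms.

Audenaert proved the case $p\ge4$ [1, §4.4]. For $2<p<4$, to my knowledge only special cases were known, even for $N=2$. Besides those in [1], they include:

- positive semidefinite $2\times2$ block matrices (King [15]);
- $2\times 2$ arrays of diagonal blocks (King and Nathanson [17]);
- the matrices $\left(\begin{smallmatrix}A&B\\B&A\end{smallmatrix}\right)$, where the statement is Hanner's inequality, conjectured for all $p$ by Ball, Carlen and Lieb [2] and proved by Heinävaara [12];
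- $2\times2$ block matrices with a zero block (Fang [6], extending an entropy inequality of Tang, Zhu, Bai and Wang).

Theorem 1 settles the additivity problems of quantum information theory when one output is a qubit. For $X\ge0$ put $S(X)=-\operatorname{Tr}X\log(X/\operatorname{Tr}X)$, with $S(0)=0$. This function is concave and homogeneous of degree one. Define
$$
\nu_q(\Phi)=\max_{\|\xi\|=1}\|\Phi(\xi\xi^*)\|_q,\qquad
E_F(\rho_{a:b})=\min_{\rho=\sum_i\phi_i\phi_i^*}\ \sum_iS(\operatorname{Tr}_b\phi_i\phi_i^*).
$$
The Holevo information $\chi(\Phi)$ of a channel is the maximum of $S(\Phi(\sum p_i\sigma_i))-\sum p_iS(\Phi(\sigma_i))$ over ensembles of input states.

**Theorem 2.**

(a) *Let $\Phi:M_d\to M_2$ be completely positive, and let $\Psi$ be any completely positive map. Then $\nu_q(\Phi\otimes\Psi)=\nu_q(\Phi)\nu_q(\Psi)$ for $1\le q\le\infty$.*

(b) *For every state $\rho$ of four systems $a,A,b,B$ with $\dim a=2$,*
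$$E_F(\rho_{aA:bB})\ge E_F(\rho_{a:b})+E_F(\rho_{A:B}).$$

(c) *For every channel $\Phi:M_d\to M_2$ and every channel $\Psi$, we have $\chi(\Phi\otimes\Psi)=\chi(\Phi)+\chi(\Psi)$. The classical capacity of $\Phi$ equals $\chi(\Phi)$.*

(d) *The entanglement cost of every state on $\mathbb C^2\otimes\mathbb C^n$ equals $E_F$. For two qubits it is therefore given by Wootters' formula* [22].

Multiplicativity and additivity both fail in high dimensions [11, 9]. Additivity was known for unital qubit channels [14] and entanglement-breaking channels [20]. In 2026 it was proved for qubit channels having a pure output (Tang, Zhu, Bai and Wang; see [6]). The capacity formula was also proved for generalized amplitude-damping channels [6]. For general qubit-to-qubit channels, King and Koldan proved (a) for $q=2$ and $q\ge4$ [16]. Part (d) was known for special families, such as those in [21].

Bourin and Lee also proved their identity for all partitions into four blocks. They left five blocks open and asked for which partitions it holds [4, Question 4.2]. It holds for all of them.

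**Theorem 3.** *Partition the positions of a $d\times d'$ matrix $T$ into sets $I_k\times J_k$, $1\le k\le r$, where $I_k,J_k$ need not be intervals. Let $T_k$ be the corresponding submatrices. Then there are $d'\times|J_k|$ isometries $U_k$ with*
$$|T|^2=\sum_{k=1}^r U_k|T_k|^2U_k^*.$$

Audenaert also conjectured the reverse of Theorem 1 for $1\le p\le2$. We obtain that only under a sign condition, in the remark ending Section 3. It is not needed for Theorems 2 and 3.

The proof of Theorem 1 has two main steps. A determinant inequality separates the two block rows. A Pick-function form of the triangle inequality then replaces each block by its norm. Passing from log-determinants to trace powers is also used in [6]. The use of Pick functions for trace inequalities goes back to Epstein [5].

## 2. Two lemmas

Fiedler's inequality [7] states that $\det(X+Y)\ge\prod_i(\lambda_i(X)+\lambda_i(Y))$ for $X,Y\ge0$, with both lists of eigenvalues in increasing order. We need an indefinite version.

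**Lemma 4.** *Let $\Omega$ be invertible and Hermitian, and let $X,Y>0$. Let $\xi_i$ and $\eta_i$ be the eigenvalues of $\Omega X$ and $\Omega Y$, in increasing order. Then $\xi_i$ and $\eta_i$ have the sign of the $i$-th smallest eigenvalue of $\Omega$, and*
$$|\det\Omega|\,\det(X+Y)\ge\prod_i|\xi_i+\eta_i|.$$

*Proof.* The matrix $\Omega X$ is similar to $X^{1/2}\Omega X^{1/2}$. So its eigenvalues are real, and Sylvester's law of inertia gives their signs.

The statement is invariant under $(\Omega,X,Y)\mapsto(C^{-1}\Omega (C^*)^{-1},C^*XC,C^*YC)$ for invertible $C$. We may therefore assume that $X+Y$ is diagonal and $\Omega=I\oplus(-I)$. Let $X_\pm,Y_\pm$ be the corresponding diagonal blocks.

For $t>0$, the matrix $X-t\Omega$ is congruent to $\operatorname{diag}(1-t/\xi_i)$. It thus has exactly $\#\{i:0<\xi_i<t\}$ negative eigenvalues. Its principal submatrix $X_+-tI$ has at most that many. Hence the $j$-th smallest eigenvalue of $X_+$ is at least the $j$-th smallest positive $\xi_i$.

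The same argument applies to $Y_+$ and, with $-\Omega$, to $X_-$ and $Y_-$. Now apply Fiedler's inequality to both factors in $\det(X+Y)=\det(X_++Y_+)\det(X_-+Y_-)$. ∎

**Lemma 5.** *Let $1<q<2$, let $s_1,\dots,s_N$ be distinct reals, and let $Q_1,\dots,Q_N$ be positive definite matrices. Put*
$$F=\sum_k\frac{Q_k}{1-s_kx},\qquad f=\sum_k\frac{\|Q_k\|_q}{1-s_kx}.$$

(i) *If $\operatorname{Im}x>0$ and $\gamma$ is $f$ or an eigenvalue of $F$, then $\gamma\neq0$ and $-\arg x<\arg\gamma<\pi-\arg x$. Consequently $f$ and the spectrum of $F$ avoid $(-\infty,0]$ when $x$ is nonreal or near $0$.*

(ii) *There is a finite, compactly supported, positive measure $\mu$ on $\mathbb R$ such that, for all those $x$,*
$$f^q-\operatorname{Tr}F^q=f^{q-1}\int\frac{d\mu(s)}{1-sx}.$$

*Proof.* (i) We have $\operatorname{Im}\frac{x}{1-sx}=\frac{\operatorname{Im}x}{|1-sx|^2}$. So $xf$ and the matrix $xF$ have positive imaginary part, and $\operatorname{Im}(x\gamma)>0$. The lower half-plane follows by conjugation. At $x=0$ both $f$ and $F$ are positive.

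(ii) Put $z=1/x$ and
$$G(z)=\sum_k\frac{Q_k}{z-s_k},\qquad g(z)=\sum_k\frac{\|Q_k\|_q}{z-s_k},\qquad h=g\,\big(1-\operatorname{Tr}(G/g)^q\big).$$
For $\operatorname{Im}z>0$, the number $g$ and the eigenvalues $\gamma_j$ of $G$ lie in the open lower half-plane. So $h$ is analytic there, and
$$h=g-\sum_jg^{1-q}\gamma_j^q .$$
We show that $\operatorname{Im}h\le0$ by examining the boundary.

- At a real point where $g$ is finite and nonzero, each $\gamma_j$ has a real limit. The term $g^{1-q}\gamma_j^q$ has a real limit unless $g$ and $\gamma_j$ have opposite signs. In that case its phase is $e^{-i\pi q}$ or $e^{i\pi(q-1)}$, and both have positive imaginary part. So the boundary value of $\operatorname{Im}h$ is at most $0$.
- Near $s_k$, the function $G/g$ is analytic, with value $Q_k/\|Q_k\|_q>0$ at $s_k$. Thus $1-\operatorname{Tr}(G/g)^q$ vanishes at $s_k$. So $h$ is analytic near $s_k$ and real on the real axis there.
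- Near infinity, $h$ is analytic, real on the real axis, and $O(1/|z|)$.
- The finitely many real zeros $z_l$ of $g$ are simple, since $g'<0$. Near them $h=O(|z-z_l|^{1-q})$.

Fix $\delta\in(q-1,1)$. The function $v(z)=\sum_l\operatorname{Re}\,(-i(z-z_l))^{-\delta}$ is harmonic on the upper half-plane, and
$$v(z)\ge\cos(\pi\delta/2)\sum_l|z-z_l|^{-\delta}.$$
The maximum principle gives $\operatorname{Im}h\le\varepsilon v$ for every $\varepsilon>0$. Hence $\operatorname{Im}h\le0$.

By the Nevanlinna representation and the behaviour at infinity, $h(z)=\int(z-s)^{-1}d\mu(s)$ with $\mu$ as stated. Finally, (i) gives $F^q=f^q(F/f)^q$. Therefore $f^q-\operatorname{Tr}F^q=f^{q-1}zh(z)$, which is (ii). ∎

## 3. Proof of Theorem 1

The case $p=2$ is an identity, and $p\ge4$ is in [1], with $p=\infty$ obtained as a limit. Let $p=2q$ with $1<q<2$.

### 3.1. Setup

Let $T$ be the block matrix, with block rows $A$ and $B$. Put $a_k=\|A_k\|_p$ and $b_k=\|B_k\|_p$, and let $M$ be the matrix with rows $a,b$. By padding with zeros and by continuity, we may assume that $N\ge2$ and that all blocks are invertible $n\times n$ matrices. Define
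$$
\kappa=\frac{|b|^2-|a|^2}{a\cdot b},\qquad \omega(u)=u-\frac1u+\kappa,\qquad u_k=\frac{a_k}{b_k},\qquad\omega_k=\omega(u_k).
$$
After multiplying the blocks by generic scalars close to $1$, we may assume that the $u_k$ are distinct and the $\omega_k$ are nonzero. The choice of $\kappa$ gives
$$\sum_k\omega_ka_kb_k=0.\tag{1}$$

The function $\omega$ increases on $(0,\infty)$. Its zeros are $u_+>0$ and $u_-=-1/u_+$, and
$$
\frac1{\omega(u)}=\frac{u}{(u-u_+)(u-u_-)}=\frac{\theta}{u-u_+}+\frac{1-\theta}{u-u_-},\qquad \theta=\frac{u_+^2}{1+u_+^2}.\tag{2}
$$

To the first row we attach the functions
$$
F(u)=\sum_k\frac{\omega_k}{u_k-u}A_kA_k^*,\qquad f(u)=\sum_k\frac{\omega_k}{u_k-u}a_k^2 .
$$
These are the functions of Lemma 5, with $x=u-u_+$, $s_k=1/(u_k-u_+)$ and $Q_k=\omega_ks_kA_kA_k^*>0$.

We also define the linear functional
$$
\mathcal L[g]=\theta\,g(u_+)+\frac1{2\pi i}\int_{-i\infty}^{i\infty}\frac{g(u)}{\omega(u)}\,du .
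$$
Suppose $g$ is analytic in the open left half-plane, and $g/\omega$ is continuous up to the imaginary axis and $O(|u|^{-1-\varepsilon})$ at infinity. Closing the contour to the left gives
$$\mathcal L[g]=\theta g(u_+)+(1-\theta)g(u_-).\tag{3}$$
For real $t\ne0,u_+$ we get
$$
\mathcal L\Big[\frac1{t-u}\Big]=w(t):=\begin{cases}1/\omega(t),&t>0,\\0,&t<0.\end{cases}\tag{4}
$$
For $t>0$ this follows from (2) and (3). For $t<0$, close the contour to the right.

A tilde denotes the same objects after the two rows are exchanged. Thus $\tilde\kappa=-\kappa$, $\tilde u_k=1/u_k$, $\tilde\omega_k=-\omega_k$, $\tilde u_+=1/u_+$ and $\tilde\theta=1-\theta$.

We shall prove
$$
\operatorname{Tr}|T|^{2q}\ \le\ \mathcal L[\operatorname{Tr}F^q]+\tilde{\mathcal L}[\operatorname{Tr}\tilde F^q]\ \le\ \mathcal L[f^q]+\tilde{\mathcal L}[\tilde f^q]\ =\ \operatorname{Tr}|M|^{2q}.\tag{5}
$$

### 3.2. The equality in (5)

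By (1), $f(0)=0$. The function $(u-u_+)f(u)$ is strictly increasing on $(-\infty,0]$, because each $x/(1-s_kx)$ is. Hence $f>0$ on $(-\infty,0)$.

Together with Lemma 5(i), this shows that for $c>0$ the power $f^c$ is analytic on $\mathbb C\setminus[0,\infty)$. It tends to $0$ at the origin and is $O(|u|^{-c})$ at infinity.

Since $\omega_k/(u_k-u_\pm)=1+1/(u_ku_\pm)$, we have
$$\sigma_\pm:=f(u_\pm)=|a|^2+\frac{a\cdot b}{u_\pm},\qquad\sigma_+>\sigma_->0.$$
Using $u_++u_-=-\kappa$ and $u_+u_-=-1$, we find
$$\sigma_++\sigma_-=|a|^2+|b|^2,\qquad \sigma_+\sigma_-=|a|^2|b|^2-(a\cdot b)^2.$$
So $\sigma_\pm$ are the eigenvalues of $MM^{\mathsf T}$.

By (3), $\mathcal L[f^q]=\theta\sigma_+^q+(1-\theta)\sigma_-^q$. Exchanging the rows gives $\tilde{\mathcal L}[\tilde f^q]=(1-\theta)\sigma_+^q+\theta\sigma_-^q$. The sum is $\operatorname{Tr}|M|^{2q}$.

### 3.3. Separating the rows

**Proposition 6.** *For every $\lambda>0$,*
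$$
\log\det(I+T^*T/\lambda)\ge\mathcal L[\operatorname{Tr}\log(I+F/\lambda)]+\tilde{\mathcal L}[\operatorname{Tr}\log(I+\tilde F/\lambda)].
$$

*Proof.* Put $U=\bigoplus_ku_kI_n$ and $\Omega=\bigoplus_k\omega_kI_n$, and define
$$K=U+\lambda^{-1}\Omega A^*A,\qquad \tilde K=U^{-1}-\lambda^{-1}\Omega B^*B.$$
Then $K-u_+=\Omega X$ and $u_+^{-1}-\tilde K=\Omega Y$, where
$$
X=\Omega^{-1}(U-u_+)+\lambda^{-1}A^*A>0,\qquad Y=\Omega^{-1}(u_+^{-1}-U^{-1})+\lambda^{-1}B^*B>0 .
$$
Since $u_+^{-1}-u_+=\kappa$, we have $X+Y=I+T^*T/\lambda$.

Let $\tau_i$ and $\alpha_i$ be the eigenvalues of $U$ and $K$ in increasing order. Let $\beta_i$ be those of $\tilde K$ in decreasing order. By Lemma 4, the three numbers $\tau_i-u_+$, $\alpha_i-u_+$ and $u_+^{-1}-\beta_i$ have the same sign, and
$$
\log\det(I+T^*T/\lambda)\ge\sum_i\log\frac{\alpha_i-\beta_i+\kappa}{\omega(\tau_i)}.\tag{6}
$$

We claim that, for $\tau>0$ and real $\alpha,\beta$ satisfying this sign condition,
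$$
D(\alpha,\beta):=\log\frac{\alpha-\beta+\kappa}{\omega(\tau)}-\int_\tau^\alpha w(t)\,dt-\int_{1/\tau}^\beta\tilde w(t)\,dt\ \ge0.\tag{7}
$$
By the symmetry between the rows, we may assume that $\tau,\alpha>u_+$ and $\beta<1/u_+$. For $\beta>0$,
$$
\partial_\alpha D=\frac1{\alpha-\beta+\kappa}-\frac1{\alpha-\alpha^{-1}+\kappa},\qquad
\partial_\beta D=\frac1{\beta^{-1}-\beta+\kappa}-\frac1{\alpha-\beta+\kappa},
$$
and all the denominators are positive. Both derivatives vanish on the curve $\alpha\beta=1$, and $D(\tau,1/\tau)=0$. So $D=0$ on that curve.

For fixed $\alpha$, the derivative $\partial_\beta D$ has the sign of $\beta-1/\alpha$. This remains true for $\beta<0$, where $\partial_\beta D=-1/(\alpha-\beta+\kappa)$. This proves (7).

It remains to identify the integrals. The identity $\det(I+CC')=\det(I+C'C)$ gives
$$\det\big(I+F(u)/\lambda\big)=\frac{\det(K-u)}{\det(U-u)}.$$
Consequently, for $u$ nonreal or near $u_+$,
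$$\operatorname{Tr}\log\big(I+F(u)/\lambda\big)=\sum_i\int_{\tau_i}^{\alpha_i}\frac{dt}{t-u}.$$
Indeed, both sides are analytic on this connected set, have the same exponential, and are real at $u_+$.

On the imaginary axis, $|(t-u)\omega(u)|\ge|u-u_+||u-u_-|$ for all real $t$. So Fubini's theorem and (4) give
$$\mathcal L[\operatorname{Tr}\log(I+F/\lambda)]=\sum_i\int_{\tau_i}^{\alpha_i}w(t)\,dt.$$
The second row gives $\sum_i\int_{1/\tau_i}^{\beta_i}\tilde w(t)\,dt$ in the same way. Combining these with (6) and (7) proves the proposition. ∎

By scaling and analytic continuation, there is $c_q>0$ such that
$$
z^q=c_q\int_0^\infty\Big(\frac z\lambda-\log\Big(1+\frac z\lambda\Big)\Big)\lambda^{q-1}d\lambda,\qquad z\notin(-\infty,0).\tag{8}
$$
The integral of the absolute value is at most $C_q|z|^q$, uniformly in $\arg z$.

By (4), $\mathcal L[\operatorname{Tr}F]=\operatorname{Tr}A^*A$ and $\tilde{\mathcal L}[\operatorname{Tr}\tilde F]=\operatorname{Tr}B^*B$. Hence
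$$\operatorname{Tr}T^*T/\lambda=\mathcal L[\operatorname{Tr}F/\lambda]+\tilde{\mathcal L}[\operatorname{Tr}\tilde F/\lambda].$$
Subtract Proposition 6 from this identity and integrate against $c_q\lambda^{q-1}d\lambda$. Fubini's theorem applies, since $F$, $\tilde F$, $1/\omega$ and $1/\tilde\omega$ are $O((1+|u|)^{-1})$ on the imaginary axis. By (8), applied to eigenvalues, we obtain the first inequality in (5).

### 3.4. Replacing the blocks by their norms

Put $g_s(u)=f(u)^{q-1}/(1-s(u-u_+))$. Lemma 5(ii) gives
$$\mathcal L[f^q]-\mathcal L[\operatorname{Tr}F^q]=\int\mathcal L[g_s]\,d\mu(s).\tag{9}$$
To justify the interchange, use $|1-sx|\ge|\operatorname{Im}x|/|x|$. On the imaginary axis it gives $|g_s/\omega|\le|f|^{q-1}/|u-u_-|$, which is integrable and independent of $s$.

It suffices to show that $\mathcal L[g_s]\ge0$ for every real $s$. For $s=0$ this follows from (3). For $s\neq0$ put $t=u_++1/s$, so that
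$$g_s(u)=f(u)^{q-1}\,\frac{t-u_+}{t-u}.$$

*Case $t\ge0$.* Formula (3) applies. When $t=0$, the pole of the last factor cancels against the zero of $1/\omega$. Also
$$\frac{t-u_+}{t-u_-}\ge\frac{u_+}{u_-}=-\frac\theta{1-\theta}.$$
Therefore
$$
\mathcal L[g_s]=\theta\sigma_+^{q-1}+(1-\theta)\sigma_-^{q-1}\frac{t-u_+}{t-u_-}\ \ge\ \theta\big(\sigma_+^{q-1}-\sigma_-^{q-1}\big)\ge0.
$$

*Case $t<0$.* By conjugation symmetry, the integral term in $\mathcal L[g_s]$ equals $\frac1\pi\operatorname{Im}\int_0^{i\infty}(g_s/\omega)\,du$. Move this path to the upper side of the positive real axis.

The integrand is $O(|u|^{-1-q})$ at infinity. Its singularities at the $u_k$ are $O(|u-u_k|^{1-q})$, hence integrable. A small semicircle above $u_+$ contributes $-i\pi\theta g_s(u_+)$, which cancels the first term of $\mathcal L$. Thus
$$
\mathcal L[g_s]=\frac1\pi\int_0^\infty\frac{\operatorname{Im}\big(f(u+i0)^{q-1}\big)}{\omega(u)}\cdot\frac{u_+-t}{u-t}\,du .
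$$
By Lemma 5(i), $\arg f(u+i0)$ lies in $[0,\pi]$ for $u>u_+$ and in $[-\pi,0]$ for $u<u_+$. On $(0,\infty)$, the function $\omega(u)$ has the sign of $u-u_+$. Since $0<q-1<1$, the integrand is nonnegative.

So (9) is nonnegative, and the same holds for the second row. This proves (5) and Theorem 1. ∎

**Remark.** Let $1<p<2$, and let $M=V|M|$ be the polar decomposition of the matrix of block $p$-norms. If $M'=V|M|^{p-1}$ has nonnegative entries, then $\|T\|_p\ge\|M\|_p$.

To see this, let $p'$ be the conjugate exponent. Choose blocks $Z_{jk}$ with $\|Z_{jk}\|_{p'}=M'_{jk}$ and $\operatorname{Tr}Z_{jk}^*T_{jk}=M'_{jk}M_{jk}$. Hölder's inequality and Theorem 1 give
$$\|M\|_p^p=\operatorname{Tr}Z^*T\le\|M'\|_{p'}\|T\|_p=\|M\|_p^{p-1}\|T\|_p .$$
The condition holds for $T=\left(\begin{smallmatrix}A&B\\B&A\end{smallmatrix}\right)$, so both ranges of Hanner's inequality follow.

## 4. Proof of Theorem 2

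The link with channels is a choice of basis in the environment. It uses the measurement of Fuchs and Caves [8]. Let $e_1,e_2$ be the standard basis of $\mathbb C^2$, and call the second tensor factor $b$.

**Lemma 7.** *Let $Z:\mathbb C^d\to\mathbb C^2\otimes\mathbb C^N$ be linear. There are orthonormal bases $(v_k)$ of $\mathbb C^N$ and $(r_i)$ of $\mathbb C^d$, and $2\times2$ diagonal unitaries $D_i$, with the following property. If $M_{jk}=\|Z^*(e_j\otimes v_k)\|$ and $\phi_i=Zr_i$, then*
$$MM^{\mathsf T}=\sum_iD_i\,(\operatorname{Tr}_b\phi_i\phi_i^*)\,D_i^*.$$

*Proof.* Write $Z\xi=\sum_je_j\otimes Z_j\xi$ and $\rho_j=Z_jZ_j^*$. For any choice of bases, both sides have diagonal $(\operatorname{Tr}\rho_1,\operatorname{Tr}\rho_2)$. We make both off-diagonal entries equal to
$$\varphi=\|Z_2^*Z_1\|_1=\operatorname{Tr}(\rho_1^{1/2}\rho_2\rho_1^{1/2})^{1/2}.$$

Suppose first that $\rho_1>0$, and put $W=\rho_1^{-1/2}(\rho_1^{1/2}\rho_2\rho_1^{1/2})^{1/2}\rho_1^{-1/2}$. Then $W\ge0$ and $\rho_2=W\rho_1W$. In an eigenbasis $(v_k)$ of $W$ we get $\sum_kM_{1k}M_{2k}=\operatorname{Tr}W\rho_1=\varphi$. For singular $\rho_1$, apply this to $\rho_1+\varepsilon I$ and take a convergent subsequence of bases.

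Next, let $(r_i)$ be an eigenbasis of a unitary polar factor of $Z_2^*Z_1$. Then $\sum_i|r_i^*Z_2^*Z_1r_i|=\varphi$. The number $r_i^*Z_2^*Z_1r_i$ is the $(1,2)$ entry of $\operatorname{Tr}_b\phi_i\phi_i^*$. Choose $D_i$ to remove its phase. ∎

We identify a vector $\psi=\sum_{j,k}e_j\otimes v_k\otimes\psi_{jk}$ of the systems $a,b,A,B$ with its coefficient matrix $T$, whose rows are indexed by $aA$ and columns by $bB$. This is a $2\times N$ block matrix, with
$$TT^*=\operatorname{Tr}_{bB}\psi\psi^*,\qquad T_{jk}T_{jk}^*=\operatorname{Tr}_B\psi_{jk}\psi_{jk}^*.$$

**Proof of (a).** By continuity we may assume $1<q<\infty$.

First, $\|C\|_{2q}$ is monotone in the entries of a nonnegative $2\times N$ matrix $C$. The positive semidefinite $2\times2$ matrix $H=(CC^{\mathsf T})^{q-1}$ has the form $c_0I+c_1CC^{\mathsf T}$ with $c_1\ge0$, so its entries are nonnegative. If $C\le C'$ entrywise, then
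$$\|C\|_{2q}^{2q}=\operatorname{Tr}HCC^{\mathsf T}\le\operatorname{Tr}HC'C'^{\mathsf T}\le\|C\|_{2q}^{2q-2}\|C'\|_{2q}^2 .$$

Now write $\Phi=\operatorname{Tr}_b(V\,\cdot\,V^*)$ and $\Psi=\operatorname{Tr}_B(V'\,\cdot\,V'^*)$. Let $\xi$ be a unit input vector for $\Phi\otimes\Psi$, with first marginal $\sigma$. Apply Lemma 7 to $Z=V\sigma^{1/2}$. Then
$$(V\otimes I)\xi=\sum_{j,k} e_j\otimes v_k\otimes\xi_{jk},\qquad\|\xi_{jk}\|=M_{jk}.$$
The matrix $T$ of the vector $(V\otimes V')\xi$ satisfies
$$\|T_{jk}\|_{2q}^2=\|\Psi(\xi_{jk}\xi_{jk}^*)\|_q\le\nu_q(\Psi)M_{jk}^2.$$
Theorem 1, monotonicity and Lemma 7 give
$$
\begin{aligned}
\|(\Phi\otimes\Psi)(\xi\xi^*)\|_q=\|T\|_{2q}^2
&\le\nu_q(\Psi)\|MM^{\mathsf T}\|_q\\
&\le\nu_q(\Psi)\sum_i\|\Phi(\sigma^{1/2}r_ir_i^*\sigma^{1/2})\|_q\le\nu_q(\Psi)\nu_q(\Phi).
\end{aligned}
$$
Product inputs give the reverse inequality.

**Proof of (b).** As $q\downarrow1$, we have $\|X\|_q=\operatorname{Tr}X-(q-1)S(X)+o(q-1)$, uniformly on bounded sets of positive semidefinite matrices. Theorem 1 is an equality at $p=2$. Squaring it and comparing first-order terms gives
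$$
S(TT^*)\ge S(MM^{\mathsf T})+\sum_{j,k}S(T_{jk}T_{jk}^*),\qquad M_{jk}=\|T_{jk}\|_2.\tag{10}
$$

Let $\rho=\psi\psi^*$ be pure. Choose $(v_k)$ by Lemma 7 with $Z=\rho_{ab}^{1/2}$. The matrices $M$ in the lemma and in (10) then coincide. By concavity and homogeneity,
$$S(MM^{\mathsf T})\ge\sum_iS(\operatorname{Tr}_b\phi_i\phi_i^*)\ge E_F(\rho_{a:b}).$$
Since $\rho_{AB}=\sum_{j,k}\psi_{jk}\psi_{jk}^*$, the last sum in (10) is at least $E_F(\rho_{A:B})$. This proves (b) for pure states. For a mixed state, apply this to an optimal decomposition and use the convexity of $E_F$.

**Proof of (c).** For a channel with Stinespring isometry $V$, the definitions give
$$\chi(\Phi)=\max_\sigma\big[S(\Phi(\sigma))-E_F(V\sigma V^*)\big],$$
as observed in [19]. Apply this formula to $\Phi\otimes\Psi$. Subadditivity of entropy and (b) give $\chi(\Phi\otimes\Psi)\le\chi(\Phi)+\chi(\Psi)$. Product ensembles give the reverse inequality.

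By induction, $\chi(\Phi^{\otimes m})=m\chi(\Phi)$. The classical capacity equals $\lim_m\chi(\Phi^{\otimes m})/m$ [13].

**Proof of (d).** Part (b) and product decompositions give $E_F(\rho^{\otimes m})=mE_F(\rho)$. The entanglement cost equals $\lim_mE_F(\rho^{\otimes m})/m$ [10]. ∎

## 5. Proof of Theorem 3

We construct a function that is bounded below and whose gradient is the defect in the desired identity. This is the Kempf–Ness idea behind Klyachko's work on sums of Hermitian matrices [18]. The argument below is self-contained.

For a Hermitian $m\times m$ matrix $H$, fix a diagonalization $H=W\operatorname{diag}(\eta_1,\dots,\eta_m)W^*$ with $W$ unitary and $\eta_1\ge\dots\ge\eta_m$. Put $\eta_{m+1}=0$, and let $W_j$ consist of the first $j$ columns of $W$. For an injective $d'\times m$ matrix $Y$, define
$$\Delta_H(Y)=\sum_{j=1}^m(\eta_j-\eta_{j+1})\log\det(W_j^*Y^*YW_j).$$

We need two properties. First, for $P>0$, concavity of the logarithm gives $\log\det(W_j^*PW_j)\ge\operatorname{Tr}W_j^*(\log P)W_j$, with equality for $j=m$. Hence
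$$\Delta_H(Y)\ge\operatorname{Tr}H\log(Y^*Y).\tag{11}$$

Second, let $YW=QR$ be the Gram–Schmidt factorization, and put $U=QW^*$. This is an isometry depending smoothly on $Y$. For Hermitian $Z$, the derivative of the $j$-th log-determinant along $\dot Y=\frac12ZY$ is $\operatorname{Tr}ZQ_jQ_j^*$, where $Q_j$ consists of the first $j$ columns of $Q$. Therefore
$$\frac d{dt}\Delta_H(Y)=\operatorname{Tr}(ZUHU^*).\tag{12}$$

Let $E_k:\mathbb C^{J_k}\to\mathbb C^{d'}$ be the coordinate inclusion. For invertible $X\in M_{d'}$ set
$$\Theta(X)=\Delta_{-|T|^2}(X)+\sum_k\Delta_{|T_k|^2}(XE_k).$$

*The function $\Theta$ is bounded below.* Put $P=X^*X$ and $P_k=E_k^*PE_k$. Fix a row index $i$. The sets $J_k$ with $i\in I_k$ partition the columns into at most $r$ parts. By the pinching inequality, $P\le r\bigoplus_{k:\,i\in I_k}P_k$. Since the logarithm is operator monotone,
$$\log P\le(\log r)I+\bigoplus_{k:\,i\in I_k}\log P_k .$$
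Evaluate both sides on the adjoint of the $i$-th row of $T$, and sum over $i$:
$$\operatorname{Tr}|T|^2\log P\le\|T\|_2^2\log r+\sum_k\operatorname{Tr}|T_k|^2\log P_k .$$
By (11), $\Theta\ge-\|T\|_2^2\log r$.

*The defect can be made zero.* By (12), the derivative of $\Theta$ along $\dot X=\frac12ZX$ is $\operatorname{Tr}Z\Gamma(X)$, where
$$\Gamma(X)=\sum_kU_k|T_k|^2U_k^*-U_0|T|^2U_0^*.$$
Here the isometries $U_k$ and the unitary $U_0$ depend smoothly on $X$.

Since $\Gamma$ is smooth and bounded, the equation $\dot X=-\frac12\Gamma(X)X$, $X(0)=I$, has an invertible solution for all $t\ge0$. Along it, $\dot\Theta=-\|\Gamma\|_2^2$. As $\Theta$ is bounded below, $\Gamma$ tends to zero along some sequence of times.

By compactness, the isometries converge along a subsequence, and their limits satisfy $\sum_kU_k|T_k|^2U_k^*=U_0|T|^2U_0^*$. Replacing $U_k$ by $U_0^*U_k$ proves the theorem. ∎

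The proof of [4, Theorem 5.1] uses the shape of the partition only through this identity, so that theorem now holds for every partition. In particular, $|T|^3\ge\sum_kV_k|T_k|^3V_k^*$ for some isometries $V_k$, which was also left open in [4].
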